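\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\mathsf G}
\newcommand{\T}{\mathsf T}
\newcommand{\f}{\mathsf f}
\newcommand{\ed}{\mathsf e}
\newcommand{\x}{\mathsf x}
\newcommand{\bl}{\mathrm b}
\newcommand{\wh}{\mathrm w}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
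\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Process-Level Height Fluctuations in Periodic Dimer Models\\ with Gaseous Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every doubly periodic weighting of the Aztec diamond, we prove that the centered height function is close in law to a Gaussian free field plus an independent harmonic function with discrete Gaussian boundary values. The approximation holds on the whole diamond and in every Sobolev space of negative order. No condition is placed on the spectral curve, and the law of the facet heights is identified without centering. Away from the phase boundaries, we prove the same theorem for astroidal zig-zag domains in any minimal periodic bipartite graph.
\end{abstract}

\tableofcontents

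\section{Introduction}
\subsection{Motivation and informal description of results}

A perfect matching of a planar bipartite graph is encoded by a height function on the faces. On a large piece of a periodically weighted lattice, the height function of a random matching concentrates around a limit shape. This shape consists of a curved \emph{liquid region} and of flat \emph{facets}, which are frozen or gaseous \cite{CKP01,KOS06}. Kenyon and Okounkov \cite{KO07} predicted that the fluctuations in the liquid region form a Gaussian free field (GFF), in a complex structure determined by the limit shape. Many cases without gaseous facets are known, for example \cite{Ken01,BF14,Dui13,Pet15,BG18}.

Berggren and Nicoletti \cite{BN25} discovered the effect of gaseous facets. In the periodically weighted Aztec diamond each such facet has a random height. These heights form a discrete Gaussian vector, and their harmonic extension is added to an independent GFF. Their result \cite[Theorems 1.1 and 1.2]{BN25} concerns moments of the centered facet heights and of the field at finitely many distinct liquid points, and it assumes that the spectral curve has maximal genus. They leave convergence of the field as a process open, and they conjecture the same description for general domains.

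Since then, Huang \cite{Hua26} has treated uniform lozenge tilings of simply connected polygons. Discrete Gaussian components caused by the topology of the domain are studied in \cite{BGG26,CD26}. These models have no gaseous phase. Berggren, Borodin and George \cite{BBG26} have introduced \emph{astroidal zig-zag graphs}, which are the analogues of the Aztec diamond in an arbitrary minimal periodic graph. They obtain the inverse Kasteleyn matrix, the limit shape and the local statistics. To our knowledge, global fluctuations have not been determined in that generality.

Here we prove process-level convergence for the Aztec diamond with \emph{all} periodic weights. Test functions may cross the arctic curve, including its cusps and tangency points, and the range of Sobolev exponents is optimal. We then obtain the same decomposition on astroidal zig-zag graphs, away from the phase boundaries. The conjecture for general domains \cite[Section 4.5]{BN25}, such as the hexagon, is not proved here.

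\subsection{Statement of results}

Let $\G_N$ be the Aztec diamond of size $N$, or an astroidal graph of scale $N$ (Definition~\ref{def:az}), and let $\cD$ be the open polygon approximated by $N^{-1}\G_N$. We use Fock's weights with periodic angles (Section~\ref{sec:weights}). Up to gauge, these include every positive periodic weighting (Appendix~\ref{app:A}), as well as quasi-periodic ones. They come with a compact Riemann surface $\cR$ of genus $g\ge0$, with period matrix $B=\ii\T$, and with a vector $e_N\in\RR^g$. For periodic weights, $\cR$ is the normalization of the spectral curve.

The real locus of $\cR$ consists of ovals $A_0,\dots,A_g$, and it bounds an open half $\cR_0$. The critical point map $q$ is a homeomorphism from the liquid region $\cL\subset\cD$ onto $\cR_0$. Each oval $A_i$, $i\ge1$, corresponds to a gaseous facet $\cF_i$. Let $\cD^\circ$ be the union of $\cL$ and all open facets. Its complement in $\cD$ lies in the arctic curve and finitely many lines. See Section~\ref{sec:geom}.

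We write $h_N(x)$ for the height of the face containing $Nx$, and we extend $\bar h_N=h_N-\EE h_N$ by zero outside the graph. Let $X_e$ be the discrete Gaussian vector with
\begin{equation}\label{eq:dg}
\PP(X_e=k)\propto\exp\bigl(-\pi(k-e)\cdot\T^{-1}(k-e)\bigr),\qquad k\in\ZZ^g,
\end{equation}
and put $\mu(e)=\EE X_e$. Let $\mathfrak g$ be an independent GFF on $\cR_0$, whose covariance is the Dirichlet Green's function $\mathcal G(z,z')\sim-\frac1{2\pi}\log|z-z'|$. Let $f_i$ be the harmonic measure of $A_i$ in $\cR_0$, and $\vec f=(f_1,\dots,f_g)$. The limiting field is
\[
\mathfrak h_e=\begin{cases}
\pi^{-1/2}\,\mathfrak g\circ q+(X_e-\mu(e))\cdot\vec f\circ q&\text{on }\cL,\\
(X_e-\mu(e))_i&\text{on }\cF_i,\\
0&\text{elsewhere.}
\end{cases}
\]

To measure the height of $\cF_i$, fix a point $y_i\in\cF_i$. The \emph{discrete component} $Z_i$ is the average of
\begin{equation}\label{eq:Z}
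h_N(\f)+\mu_i(e_N+\cE_\f)
\end{equation}
over the disc of macroscopic radius $N^{-1/2}$ around $y_i$. Here $e_N+\cE_\f\in\RR^g$ is the argument of the theta function at the face $\f$ in the weights \eqref{eq:K}. The second term is explicit and removes the tilt of the facet. We do not center $Z=(Z_1,\dots,Z_g)$.

\subsubsection{The Aztec diamond}

\begin{theorem}\label{thm:aztec}
Let $\G_N$ be the Aztec diamond with any positive doubly periodic weights, or with any Fock weights with periodic angles. For every $s>0$, the L\'evy--Prokhorov distance between the laws of
\[
(\bar h_N,Z)\qquad\text{and}\qquad(\mathfrak h_{e_N},X_{e_N})
\]
on $H^{-s}(\RR^2)\times\RR^g$ tends to zero. Moreover, each joint cumulant of the variables $Z_i$ and $\langle\bar h_N,\varphi\rangle$, $\varphi\in H^s(\RR^2)$, differs from its counterpart by $O(N^{-c})$. The exponent $c>0$ may depend on $s$ and on the order of the cumulant.
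\end{theorem}

In particular, $\bar h_N$ converges in law along every subsequence on which $e_N$ converges modulo $\ZZ^g$. The range $s>0$ is optimal, since the GFF is not in $L^2$. Near the arctic curve the proof relies on the following bound, in which the exponent $3$ is presumably not sharp.

\begin{theorem}\label{thm:var}
In the setting of Theorem~\ref{thm:aztec}, $\Var h_N(\f)\le C\log^3N$ for all $N\ge2$ and all faces $\f$. Moreover, $\max_\f|\bar h_N(\f)|\le C\log^2N$ with probability tending to one.
\end{theorem}

\subsubsection{Astroidal zig-zag graphs}

\begin{theorem}\label{thm:az}
Let $\G_N$ be an astroidal sequence in a minimal periodic bipartite graph, with any positive periodic weights or any Fock weights with periodic angles. For every $\chi\in C_c^\infty(\cD^\circ)$, the conclusions of Theorem~\ref{thm:aztec} hold for $(\chi\bar h_N,Z)$ and $(\chi\mathfrak h_{e_N},X_{e_N})$.
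\end{theorem}

In both theorems it follows that the distance from $Z$ to $\ZZ^g$ tends to zero in probability. The law of the nearest lattice point is within $o(1)$ of \eqref{eq:dg}, with $e=e_N$, in total variation.

\subsection{Proof outline}

We start from the double integral formula for the inverse Kasteleyn matrix \cite{BB23,BdT24,BBG26}. As in \cite{Ken01,BF14,BN25}, cumulants of heights are sums over disjoint dual paths.

\paragraph{The analytic part.} We sum over the edges of a path before evaluating any integral asymptotically, in the spirit of \cite{Dui13}. By Fay's identity the sum telescopes, and the limit appears as a residue swept out by the crossing point of two contours. No oscillating sums or Airy asymptotics occur, and the error is a power of $N$.

For Theorem~\ref{thm:var}, the same telescoping writes the variance as a fourfold integral. We move its contours to level sets of the action, which needs no information about the type of the critical points. The double-dimer model then turns variance bounds into bounds on all moments.

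\paragraph{The algebraic part.} We identify the limiting cumulants through the theta function identity used in \cite{BN25}. The telescoping also gives the mean, which fixes the centering of $Z$.

\subsection{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:bg} defines the model and describes its phases.
\item Section~\ref{sec:fluct} states the steepest descent lemmas and computes the height cumulants.
\item Section~\ref{sec:gff} proves Theorems~\ref{thm:aztec} and~\ref{thm:az}.
\item Section~\ref{sec:steep} proves the steepest descent lemmas and Theorem~\ref{thm:var}.
\item The appendices treat singular spectral curves and the inverse Kasteleyn formula.
\end{itemize}

\section{Background}\label{sec:bg}

Constants $c,C>0$ may depend on the lattice, $\cD$, $\cR$, the angles, and the order of the moment considered. They do not depend on $N$ or $e_N$.

\subsection{Tracks and domains}

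Let $\G$ be a periodic planar bipartite graph. We assume that all degrees are at least three, since vertices of degree two can be contracted. A \emph{track} is a zig-zag path, drawn through the midpoints of its edges and oriented with white vertices on its left. We assume that $\G$ is \emph{minimal}: tracks are simple, are not closed, and form no parallel bigons.

The tracks fall into families $j\in\ZZ/n\ZZ$ according to their asymptotic direction, numbered counterclockwise. In a minimal graph, tracks of one family are disjoint, and the tracks around a vertex belong to distinct families, in cyclic order; see \cite{BCT22}.

For each $j$, choose a strip between two consecutive tracks of family $j$. For a vertex or face $\mathsf v$, let $L_j(\mathsf v)$ be the number of tracks of this family between the strip and $\mathsf v$, counted positively to the right. The sum $\sum_jL_j$ is constant on faces, and we require it to be zero. It then equals $1$ on black vertices and $-1$ on white vertices. For an edge $\ed=\wh\bl$ put $L_j(\ed)=\frac12(L_j(\bl)+L_j(\wh))$. Then $L_j(\ed)>0$ if and only if $L_j(\bl)>0$, and $L_j(\ed)<0$ if and only if $L_j(\wh)<0$.

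\begin{definition}\label{def:az}
Suppose that the strips depend on $N$ so that $L_j=N\ell_j(x)+O(1)$ at position $Nx$, for fixed affine functions $\ell_j$. Suppose that the lines $\ell_j=0$ carry the $n$ successive sides of a simple polygon $\cD$. Suppose also that the cyclic sequence $(\ell_j(x))_j$ has four sign changes in $\cD$ and two outside. Let $\G_N$ consist of the edges $\ed$ for which $(L_j(\ed))_j$ has four sign changes. We call $(\G_N)$ an \emph{astroidal sequence}.
\end{definition}

For large $N$, the graph $\G_N$ is bounded by one track from each family, as in \cite{BBG26}. The nonzero entries of $(L_j(\ed))_j$ form four \emph{runs} of constant sign. We number them cyclically, with runs $1$ and $3$ negative, consistently over $\G_N$. Appendix~\ref{app:B} justifies these statements.

For the Aztec diamond, place black vertices at the points $(k,l)$ of type (odd, even) and white vertices at those of type (even, odd). Then $\cD=(0,2)^2$ and
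\begin{equation}\label{eq:aztec}
L_1=-\lceil l/2\rceil,\qquad L_2=\lceil k/2\rceil,\qquad L_3=\lfloor l/2\rfloor-N,\qquad L_4=N-\lfloor k/2\rfloor .
\end{equation}

\subsection{Theta functions, weights, and height function}\label{sec:weights}

Let $\cR$ be an M-curve of genus $g$, with conjugation $u\mapsto\bar u$. Its half $\cR_0$ is a planar domain, and we orient $A_0$ as part of its boundary. Let $\vec\omega$ be the holomorphic forms dual to $A_1,\dots,A_g$. Orientations are chosen so that $\int_{\bar q}^q\vec\omega=B\vec f(q)$ along symmetric paths through $A_0$. Let $\theta$ be the theta function, which is positive on $\RR^g$, and let $E(u,v)\sim v-u$ be the prime form. Distances $d(u,v)$ and sizes of forms refer to a fixed smooth conformal metric that is invariant under conjugation.

Fix disjoint open arcs $I_1,\dots,I_n\subset A_0$ in cyclic order. Assign periodically to each track of family $j$ an \emph{angle} in $I_j$. A \emph{gap} is a component of $A_0\setminus\{\text{angles}\}$. We fix a convex corner of $\cD$, between sides $j_0$ and $j_0+1$, and let $o$ be the gap between these two families. Inside $\theta$ and $\mu$, points and divisors stand for their Abel images. For angles these are computed along $A_0$ cut at $o$.

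Let $\cE_{\mathsf v}$ be the signed sum of the angles of all tracks counted by the numbers $L_j(\mathsf v)$. Draw an edge $\wh\bl$ with $\wh$ on the left, the face $\f$ above and the face $\f'$ below. Its two tracks have angles $\alpha,\beta$, where $\cE_\bl=\cE_\f+\alpha=\cE_{\f'}+\beta$. Fock's Kasteleyn matrix \cite{Foc15,BCT22} is
\begin{equation}\label{eq:K}
K(\wh,\bl)=\frac{E(\alpha,\beta)}{\theta(e+\cE_\f)\,\theta(e+\cE_{\f'})},\qquad e=e_N\in\RR^g .
\end{equation}
For a fixed weighting of $\G$, the vector $e_N+\cE_\f$ does not depend on $N$. This determines how $e_N$ evolves. For the Aztec diamond it is the linear flow of \cite{BB23,BN25}.

The edges with $o\subset(\alpha,\beta)$ form a perfect matching $M_o$ of $\G$. The height function of a matching $M$ of $\G_N$ is defined by
\[
h_N(\f')-h_N(\f)=\one_{\wh\bl\in M}-\one_{\wh\bl\in M_o},
\]
with $h_N=0$ on an exterior face at the chosen corner.

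For a divisor $\cE$ write $E_\cE(u)=\prod_aE(a,u)^{\cE(a)}$. Define
\begin{align*}
\psi_\bl(u)&=\frac{\theta(u-e-\cE_\bl)}{E_{\cE_\bl}(u)},&
\psi_\wh(v)&=\theta(v+e+\cE_\wh)E_{\cE_\wh}(v),\\
S(u,v)&=\frac{\theta(v-u+e)}{\theta(e)E(u,v)},&
S_\f(u,v)&=\frac{\theta(v-u+e+\cE_\f)}{\theta(e+\cE_\f)E(u,v)}\,\frac{E_{\cE_\f}(v)}{E_{\cE_\f}(u)} .
\end{align*}
All products integrated below are single-valued forms. Since $e$ is real, $S$ has unimodular multipliers and $|S(u,v)|\le C/d(u,v)$. The same holds for the first factor of $S_\f$. The theta factors of $\psi_\bl$ and $\psi_\wh$ are bounded on each half of $\cR$.

Fay's trisecant identity \cite{Fay73} takes the form
\begin{equation}\label{eq:fay}
K(\wh,\bl)\,\psi_\bl(u)\psi_\wh(v)=S_\f(u,v)-S_{\f'}(u,v).
\end{equation}
Indeed, the right side has no pole on the diagonal, so it is a multiple of $\psi_\bl(u)\psi_\wh(v)$ by Riemann--Roch. The constant is found at $(u,v)=(\beta,\alpha)$.

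\subsection{Exact formula for the inverse Kasteleyn matrix}

For a path $C$ in $\overline{\cR_0}$ write $\int_{[C]}=\frac1{2\pi\ii}(\int_C-\int_{\bar C})$. Arcs of the real locus contribute nothing to this integral. In a double integral, $u$ runs over the first contour and $v$ over the second, and we integrate in $v$ first. We write $(C\cdot C')_\zeta=\pm1$ for the sign of a crossing $\zeta$.

\begin{lem}\label{lem:cross}
Let $\Phi(u,v)$ be a bidifferential whose only singularity, in the region considered, is a pole on the diagonal. Put $\varrho(u)=\Res_{v=u}\Phi$ and fix a point $\zeta_0$. Then
\[
\int_{[C]}\int_{[C']}\Phi-\sum_{\zeta\in C\cap C'}(C\cdot C')_\zeta\int_{[\zeta_0\to\zeta]}\varrho
\]
is unchanged by deformations of $C$ and $C'$ in which endpoints stay fixed or slide along the real locus. The only exception is when two endpoints pass each other at a real point $p$. Then the term $\zeta=p$ appears or disappears.
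\end{lem}
\begin{proof}
The inner integral is holomorphic in $u$ off $C'\cup\bar C'$, and it jumps by $\varrho$ across these paths. Apply Cauchy's theorem. A path may also be moved across a compact oval, since a loop along that oval cancels with its conjugate.
\end{proof}

We use the following facts from \cite[Section 3]{BCT22}. The zeros and the poles of $E_{\cE_\wh-\cE_\bl}$ lie in two disjoint arcs of $A_0$. For each pair $\bl,\wh$ there is a point $p_{\bl\wh}\in A_0$, lying in the arc of zeros whenever zeros exist, such that
\[
A^\zeta(\bl,\wh)=\int_{[p_{\bl\wh}\to\zeta]}\psi_\bl\psi_\wh
\]
is a two-sided inverse of $K$ on $\G$ for every $\zeta\in\overline{\cR_0}\setminus\{\text{angles}\}$. For an edge, $p_{\bl\wh}\notin[\alpha,\beta]$.

If $\cO$ is a gap or a compact oval, then $A^\zeta$ is constant for $\zeta\in\cO$, and we call it $A^\cO$. Put $\varrho_\f=(S_\f-S)|_{v=u}$. By \eqref{eq:fay}, every edge satisfies
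\begin{equation}\label{eq:Aedge}
K(\wh,\bl)A^\zeta(\bl,\wh)=\one_{\wh\bl\in M_o}+\int_{[o\to\zeta]}(\varrho_\f-\varrho_{\f'}).
\end{equation}

A pair of paths $(C_\ed,C'_\ed)$ is \emph{admissible} for an edge $\ed$ of $\G_N$ if $C_\ed$ goes from run $1$ to run $3$ of $\ed$, and $C'_\ed$ goes from run $2$ to run $4$. Here a run is identified with the union of its arcs $I_j$.

\begin{prop}\label{prop:inverse}
Let $N$ be large, and let $\ed=\wh\bl$ and $\ed'=\wh'\bl'$ be edges of $\G_N$. For admissible paths $C=C_\ed$ and $C'=C'_{\ed'}$ in general position, the inverse of $K$ on $\G_N$ is
\begin{equation}\label{eq:inverse}
K^{-1}(\bl,\wh')=\int_{[C]}\int_{[C']}\psi_\bl(u)S(v,u)\psi_{\wh'}(v)+\sum_{\zeta\in C\cap C'}(C\cdot C')_\zeta\,A^\zeta(\bl,\wh').
\end{equation}
\end{prop}

This is a deformation-invariant version of the formulas of Boutillier and de Tili\`ere \cite{BdT24} and of Berggren, Borodin and George \cite{BBG26}. We verify it in this form in Appendix~\ref{app:B}.

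\subsection{The critical point map and the facets}\label{sec:geom}

We adapt the count of critical points in \cite{BB23,BB24}. For an angle $a\in I_j$, let $\ell_a$ be $\ell_j$ times the proportion of tracks of family $j$ that have angle $a$. Then $\cE_{\mathsf v}(a)=N\ell_a(x)+O(1)$ at position $Nx$. The \emph{action} and its differential are
\[
U_x=-\sum_a\ell_a(x)\log|E(a,\cdot)|,\qquad\Omega_x=2\partial U_x .
\]
The function $U_x$ is invariant under conjugation, harmonic off the angles, and affine in $x$. We write $\Omega^v=\Omega_{x+v}-\Omega_x$.

We regard such differentials as holomorphic sections of the canonical bundle twisted by the set of angles. A vanishing residue therefore counts as a zero. By compactness of the unit sphere of sections, every nonzero section satisfies
\begin{equation}\label{eq:size}
|\Omega(u)|\asymp\|\Omega\|\prod_{\text{zeros }z}d(u,z)\Big/\prod_ad(u,a).
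\end{equation}

Suppose that $\Omega_x$ or $\Omega^v$ has $k$ poles, whose residues change sign $2r$ times. As a form it has $2g-2+k$ zeros. It changes sign between any two consecutive poles with residues of equal sign, and at least twice on each compact oval. This leaves $2r-2$ \emph{extra zeros}. So $\Omega_x$ has two extra zeros for $x\in\cD$ and none otherwise. For $v\ne0$ the section $\Omega^v$ has only real simple zeros, because $r=1$ and its vanishing residues lie at the sign changes.

Consequently, for each $q\in\overline{\cR_0}$ there is a unique point $\x(q)$ such that $\Omega_{\x(q)}$ vanishes on the divisor $q+\bar q$. It solves an invertible linear system. Near the real locus this system reads $\re\Omega_x(q)=\im\Omega_x(q)/\im q=0$. Hence $\x$ is real-analytic on $\overline{\cR_0}$, and in particular Lipschitz. It is injective off the angles, since there are at most two extra zeros. The \emph{liquid region} is $\cL=\x(\cR_0)$, the \emph{critical point map} is $q=\x^{-1}$, and the \emph{arctic curve} is $\x(\partial\cR_0)$.

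Let $\cO$ be a gap or a compact oval. The \emph{facet} $\cF_\cO$ is the set of $x$ for which there are four successive points $r_1,\dots,r_4\in\cO$ at which $U_x$ is alternately above and below some level $\lambda$. It is an open subset of $\cD$, and we put $\cF_i=\cF_{A_i}$. We call $x$ \emph{$\delta$-deep} if one can choose $|U_x(r_k)-\lambda|\ge\delta$ and $d(r_k,\text{angles})\ge\exp(-1/\delta)$ for all $k$.

\begin{lem}\label{lem:geom}
\begin{enumerate}[(a)]
\item A point of $\cD$ off the arctic curve and the lines $\ell_j=0$ lies in $\cL$ or in a facet. The facet $\cF_i$ is the interior of the Jordan curve $\x(A_i)$.
\item Each component of $\cF_\cO$ has infinitely many \emph{entry points}. These are points $p\in\cO$ at which $\Omega_{\x(p)}$ vanishes to order exactly two, together with a vector $v_p$ such that $\x(p)+\eta v_p$ lies in the component and is $c\eta^{3/2}$-deep for small $\eta>0$.
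\item For the Aztec diamond and small $\delta$, a point of a facet at distance at least $\delta$ from its boundary is joined to a fixed point of its component by a path of $\delta^C$-deep points, of length at most $\delta^{-C}$.
\end{enumerate}
\end{lem}
\begin{proof}
Exclude $\x(\overline\cO)$ and the lines, at most two, on which a residue at an end of $\cO$ vanishes. Elsewhere the zeros in $\cO$ are simple, and $x\in\cF_\cO$ exactly when both extra zeros lie in $\cO$. This condition is locally constant. So $\partial\cF_\cO$ lies in the excluded set. Each component is bounded, and therefore has infinitely many points of $\x(\cO)$ on its boundary.

If $\Omega_{\x(p)}$ has a triple zero at $p$, then $\x'(p)=0$. This happens at finitely many $p$, because $\x$ is analytic and injective. Near any other $p\in\cO$, for $x$ near $\x(p)$,
\begin{equation}\label{eq:fold}
\Omega_x=\bigl((z-r(x))^2-\Delta(x)\bigr)a_x(z)\,dz,\qquad a_x\ne0,\quad\nabla\Delta\ne0 .
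\end{equation}
The side $\Delta<0$ is liquid. On the side $\Delta>0$, the restriction of $U_x$ to $\cO$ has a local maximum and a local minimum whose values differ by order $\Delta^{3/2}$. This proves (a) and (b).

For (c), let $x$ be at distance at least $\delta$ from $\partial\cD$ and from the arctic curve. All residues have size at least $c\delta$, so the zeros of $\Omega_x$ are at distance at least $c\delta$ from the angles. If two real zeros are within $\epsilon$ of a real point $r$, the linear system above gives $|x-\x(r)|\le C\epsilon$. So the zeros are $c\delta$-separated. By \eqref{eq:size}, consecutive critical values on $\cO$ differ by at least $\delta^C$.

Take the $r_k$ to be critical points, completed if necessary by points at distance $\exp(-\delta^{-2})$ from the ends of $\cO$. This shows that $x$ is $\delta^C$-deep. Finally, the facet is bounded by finitely many arcs that are analytic up to their endpoints. By their Puiseux expansions these arcs have finite order of contact. Hence $x$ can be joined to a fixed point while staying at distance $\delta^C$ from the boundary.
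\end{proof}

\subsection{Discrete Gaussian random variables}

Completing the square in \eqref{eq:dg} and applying Poisson summation gives
\begin{equation}\label{eq:mgf}
\log\EE\exp(z\cdot X_e)=z\cdot e+\frac{z\cdot\T z}{4\pi}+\log\frac{\theta(e+\T z/2\pi)}{\theta(e)} .
\end{equation}
In particular $\mu(e)=e+\frac1{2\pi}\T\nabla\log\theta(e)$. We also have
\[
\varrho_\f=d\log E_{\cE_\f}+\bigl(\nabla\log\theta(e+\cE_\f)-\nabla\log\theta(e)\bigr)\cdot\vec\omega .
\]
The $B$-periods of $d\log E_{\cE_\f}$ are $2\pi\ii$ times the Abel image of $\cE_\f$. Therefore
\begin{equation}\label{eq:period}
\int_{[o\to A_i]}\varrho_\f=\mu_i(e+\cE_\f)-\mu_i(e).
\end{equation}

\section{Fluctuations of the height function}\label{sec:fluct}

Fix $m\ge2$ and finitely many entry points. We use three scales,
\[
\delta=N^{-\epsilon},\qquad\rho=\delta^M,\qquad\eta=\rho^{12}.
\]
First $M$ is chosen large, and then $\epsilon>0$ is chosen small. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. Distances in the graph are macroscopic, that is, divided by $N$.

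\subsection{Steepest descent lemmas}

The lemmas of this subsection are proved in Section~\ref{sec:steep}.

Call $q\in\cR_0$ \emph{regular} if it is at distance at least $\delta$ from the real locus, or lies in a small fixed neighborhood of a chosen entry point. Put $\phi(q)=U_{\x(q)}(q)$ and $V_q=U_{\x(q)}-\phi(q)$. The \emph{cross} at $q$ consists of two geodesic segments $c_q$ and $c'_q$ of half-length $\rho$, centered at $q$. They point in the directions of steepest descent and steepest ascent of $V_q$, and are oriented so that $c_q\cdot c'_q=1$. A segment that meets the real locus is stopped there and continued along it, away from $q$, for length $\rho$.

\begin{lem}[Crosses]\label{lem:local}
Let $q$ be regular, at distance $\sigma$ from the real locus. At distance $\tau$ from $q$ on the geodesic part of $c_q$, we have $V_q\le-\delta^C(\sigma+\tau)\tau^2$. Moreover, $V_q\le0$ on $c_q$ and $V_q\le-\rho^4$ at its ends. The same holds for $-V_q$ on $c'_q$. The directions of the cross are $\delta^{-C}$-Lipschitz in $q$. Here $C$ does not depend on $M$.
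\end{lem}

\begin{lem}[Localization]\label{lem:localize}
Let $q,q'$ be regular, and let the edges $\wh\bl$ and $\wh'\bl'$ be within $C\eta$ of $\x(q)$ and $\x(q')$. Put
\[
\tilde K(\bl,\wh')=\int_{[c_q]}\int_{[c'_{q'}]}\psi_\bl(u)S(v,u)\psi_{\wh'}(v).
\]
After possibly reversing both segments of a cross, in a way that depends only on that cross and its edge, the following hold.
\begin{enumerate}[(a)]
\item If $d(q,q')\ge\delta$ and $|\x(q)-\x(q')|\ge\rho$, then, with $\Gamma=\exp(N\phi(q)-N\phi(q'))$,
\[
|\tilde K(\bl,\wh')|\le\Gamma\exp(N\rho^6),\qquad|K^{-1}(\bl,\wh')-\tilde K(\bl,\wh')|\le\Gamma\exp(-N\rho^4/2).
\]
\item For a single edge and $q'=q$, the quantity $K^{-1}(\bl,\wh)-\tilde K(\bl,\wh)-A^q(\bl,\wh)$ is negligible.
\end{enumerate}
\end{lem}

\begin{lem}[Nearby liquid edges]\label{lem:bulk}
Every point of $\cL$ has a fixed neighborhood in which edges at distance $r$ satisfy $|\Cov(\one_\ed,\one_{\ed'})|\le C(1+Nr)^{-2}$.
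\end{lem}

\begin{lem}[Facets]\label{lem:facet}
Let $x$ be $\delta$-deep in $\cF_\cO$. Up to negligible errors, edges $\ed=\wh\bl$ and $\ed'$ within $\delta^3$ of $x$, at distance $r$ from each other, satisfy
\[
\PP(\ed)=K(\wh,\bl)A^\cO(\bl,\wh),\qquad|\Cov(\one_\ed,\one_{\ed'})|\le C\exp(-cNr).
\]
In a fixed neighborhood of the chosen corner, $\PP(\ed)-\one_{\ed\in M_o}$ is negligible and every point of $\cD$ lies in $\cF_o$.
\end{lem}

Since $\epsilon$ is arbitrarily small, Lemma~\ref{lem:facet} also applies with any fixed positive power of $\delta$. Let $\cF_*$ be the component of $\cF_o$ at the corner. By \eqref{eq:Aedge} and a union bound, with probability one up to a negligible error, $h_N$ vanishes near any given path of $\delta^C$-deep points that starts near the corner.

\subsection{Summation along one path}

Let $\gamma$ be a path of length at most $1/\delta$ whose non-real points are regular. It starts at an entry point of $\cF_*$ and ends in $\cR_0$ or at another entry point. We attach a \emph{terminal face} to each end:
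\begin{itemize}
\item at $q\in\cR_0$, the face at $\x(q)$;
\item at an entry point $p$, any face within $2N^{-1/2}$ of $\x(p)+\eta v_p$.
\end{itemize}

Choose points $q_0,\dots,q_R\in\cR_0$ along $\gamma$ at spacing at most $\eta$. They reach a non-real end, and they stop at distance $\eta$ from a real end. Choose faces $\f_0,\dots,\f_{R+1}$, the first and last being terminal, and join $\f_k$ to $\f_{k+1}$ by a dual path within $C\eta$ of $\x(q_k)$. Give each crossed edge the sign $\pm$ with which it enters $h_N(\f_{R+1})-h_N(\f_0)$. By the previous subsection, $h_N(\f_0)=0$ except with negligible probability.

Let $O$ be the $\delta/10$-neighborhood of $\gamma\cup\bar\gamma$. Let $\Phi$ be holomorphic on $O\times O$, with the multipliers that make $S_\f\Phi$ a bidifferential. Define
\[
\Lambda_\gamma\Phi=\sum_{k=0}^R\ \sum_{\wh\bl\text{ in piece }k}\pm K(\wh,\bl)\int_{[c_{q_k}]}\int_{[c'_{q_k}]}\psi_\bl(u)\psi_\wh(v)\Phi(u,v).
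\]
Reversing both segments of a cross does not change this expression.

\begin{lem}\label{lem:path}
We have $\Lambda_\gamma\Phi=\int_{[\gamma]}\Phi(u,u)+O(\delta^{-C}N^{-1/2}\sup|\Phi|)$.
\end{lem}
\begin{proof}
Assume $\sup|\Phi|=1$, and put $J(\f,q)=\int_{[c_q]}\int_{[c'_q]}S_\f\Phi$. By \eqref{eq:fay}, piece $k$ contributes $J(\f_k,q_k)-J(\f_{k+1},q_k)$. Hence
\[
\Lambda_\gamma\Phi=J(\f_0,q_0)+\sum_{k=1}^R\bigl(J(\f_k,q_k)-J(\f_k,q_{k-1})\bigr)-J(\f_{R+1},q_R).
\]

\emph{The middle terms.} Move the cross from $q_{k-1}$ to $q_k$. Its non-real ends move by at most $\delta^{-C}\eta$, and they stay at distance $c\rho$ from the other segment. By Lemma~\ref{lem:local}, $|S_{\f_k}|\le\exp(-N\rho^4/2)$ when one variable is on the trace of such an end. The residue of $S_{\f_k}\Phi$ on the diagonal is $\Phi(u,u)$. By Lemma~\ref{lem:cross}, the $k$th term is $\int_{[q_{k-1}\to q_k]}\Phi(u,u)$ up to a negligible error.

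\emph{An end in $\cR_0$.} Here the face is within $O(1/N)$ of $\x(q_R)$, and $q_R$ will always be at distance at least $\delta$ from the real locus. The two segments are perpendicular, so
\[
|J(\f_{R+1},q_R)|\le\delta^{-C}\iint\frac{\exp(-N\delta^C(\tau^2+\tau'^2))}{|\tau|+|\tau'|}\,d\tau\,d\tau'\le\delta^{-C}N^{-1/2}.
\]

\emph{An end at an entry point $p$.} Consider $\f_0$, at position $x$; the other end is treated identically. In \eqref{eq:fold} we have $\Delta\asymp\eta$. Suppose $a_x>0$, the other case being its mirror image. Move $c_{q_0}$ to the segment that leaves $r+\sqrt\Delta$ at angle $\pi/4$, and $c'_{q_0}$ to the segment that leaves $r-\sqrt\Delta$ at angle $3\pi/4$. The ends move by $O(\sqrt\eta)$, at negligible cost. The crossing moves to the real locus and disappears.

By \eqref{eq:fold}, $U_x$ decreases along the first new segment and increases along the second. So $U_x(u)-U_x(v)\le-c\eta^{3/2}$ on them, and the new double integral is negligible. Lemma~\ref{lem:cross} gives $J(\f_0,q_0)=\int_{[p\to q_0]}\Phi(u,u)$ up to a negligible error.
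\end{proof}

\subsection{Limiting height cumulants}

Paths $\gamma_1,\dots,\gamma_m$ as above are \emph{separated} if their mutual distances are at least $\delta$, and their non-real ends are at distance at least $\delta$ from the real locus.

There is $\beta_m\in(0,1)$ such that separated paths exist whenever the prescribed real ends are distinct entry points, and the prescribed non-real ends are at distance at least $\delta^{\beta_m}$ from each other and from the real locus. To see this, start from a fixed system of disjoint paths and drag the non-real ends to their targets one at a time. Each can be dragged through a tube of width $c\delta^{\beta_m}$ that avoids the other ends and the real locus. This distorts distances by at most $\delta^{-C\beta_m}$.

\begin{theorem}\label{thm:cum}
Let $\gamma_1,\dots,\gamma_m$ be separated, with terminal faces $\f^1,\dots,\f^m$ at their final ends. Then
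\begin{equation}\label{eq:cum}
\kappa\bigl[h_N(\f^1),\dots,h_N(\f^m)\bigr]=(-1)^{m-1}\int_{[\gamma_1]}\cdots\int_{[\gamma_m]}\sum_{\pi}\prod_{j=1}^mS(u_{\pi(j)},u_j)+O(\delta^{-C}N^{-1/2}),
\end{equation}
where $\pi$ runs over the $m$-cycles.
\end{theorem}
\begin{proof}
Points $q,q'$ on different paths satisfy $|\x(q)-\x(q')|\ge\delta^C\ge\rho$. Near two distinct entry points this follows from the injectivity of $\x$. Otherwise we may order the two points so that $q'$ is at distance at least $c\delta$ from all zeros of $\Omega_{\x(q)}$. Then \eqref{eq:size} gives $|\Omega_{\x(q)}(q')|\ge\delta^C$, whereas $\Omega_{\x(q')}(q')=0$.

So the dual paths are disjoint. By the determinantal formula \cite{Ken97}, distinct edges $\ed_j=\wh_j\bl_j$ satisfy
\[
\kappa[\one_{\ed_1},\dots,\one_{\ed_m}]=(-1)^{m-1}\sum_\pi\prod_jK(\wh_j,\bl_j)K^{-1}(\bl_j,\wh_{\pi(j)}).
\]
Sum this with signs over the $m$ dual paths, and replace $K^{-1}$ by $\tilde K$. The factors $\Gamma$ of Lemma~\ref{lem:localize}(a) cancel around each cycle, so the error is negligible. The result is
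\[
(-1)^{m-1}\sum_\pi\Lambda_{\gamma_1}\cdots\Lambda_{\gamma_m}\prod_jS(v_{\pi(j)},u_j),
\]
where $\Lambda_{\gamma_j}$ acts on $(u_j,v_j)$. On the neighborhoods of the paths, the product is holomorphic and bounded by $\delta^{-C}$. Apply Lemma~\ref{lem:path} to each pair of variables in turn.
\end{proof}

\begin{prop}\label{prop:mean}
The difference $\EE Z-\mu(e_N)$ is negligible.
\end{prop}
\begin{proof}
Take a path $\gamma$ that ends at an entry point of $\cF_i$. Define $J$ as above with $\Phi(u,v)=S(v,u)$, and put
\[
H(\f,q)=J(\f,q)+\int_{[o\to q]}\varrho_\f .
\]
All equalities in this proof hold up to negligible errors. By Lemma~\ref{lem:localize}(b), \eqref{eq:fay} and \eqref{eq:Aedge}, the quantity $\EE h_N(\f)+H(\f,q_k)$ is constant along piece $k$.

The residue of $S_\f(u,v)S(v,u)$ at $v=u$ is $-\varrho_\f$. The deformations in the proof of Lemma~\ref{lem:path} therefore give
\[
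H(\f_k,q_k)=H(\f_k,q_{k-1}),\qquad H(\f_0,q_0)=0,\qquad H(\f_{R+1},q_R)=\int_{[o\to A_i]}\varrho_{\f_{R+1}} .
\]
By \eqref{eq:period}, the mean of \eqref{eq:Z} at $\f_{R+1}$ is $\mu_i(e_N)$. By Lemma~\ref{lem:facet}, \eqref{eq:Aedge} and \eqref{eq:period}, this mean is constant along paths of $\delta^C$-deep points. Such paths reach the disc around $y_i$, by Lemma~\ref{lem:geom}(a) and (b).
\end{proof}

\section{Gaussian free field and discrete component}\label{sec:gff}

Let $h^\sharp(x)$ be the average of $\bar h_N$ over the disc of radius $N^{-1/2}$ around $x$. Thus $h^\sharp(y_i)=Z_i-\EE Z_i$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\subsection{Moment bounds and the discrete components}

The next lemma combines the double-dimer expansion with a factorization used by Lebowitz, Pittel, Ruelle and Speer \cite{LPRS16}.

\begin{lem}\label{lem:indep}
Up to a constant, a height difference $Y=h_N(\f)-h_N(\f')$ is distributed as a sum of independent variables with values in $\{0,1,2\}$. In particular, $\|Y-\EE Y\|_p\le C_p(1+\sqrt{\Var Y})$.
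\end{lem}
\begin{proof}
Superimpose two independent matchings, and let $\mathcal N$ be the number of loops that separate $\f$ from $\f'$. Given the loops, the difference of the two copies of $Y$ is a sum of $\mathcal N$ independent uniform signs. Hence
\[
|\EE\exp(\ii tY)|^2=\EE(\cos t)^{\mathcal N}>0\qquad\text{for }|t|<\pi/2 .
\]
Tilting by $r^Y$ with $r>0$ gives another dimer measure. So $\EE z^Y$ has no zero with $\re z>0$. Its real linear and quadratic factors therefore have nonnegative coefficients, and after normalization they are probability generating functions. The moment bound is Rosenthal's inequality.
\end{proof}

\begin{lem}\label{lem:flat}
Let $x$ be $\delta$-deep, $|v|\le\delta^3/10$, and $p\ge2$. Then
\[
\|\bar h_N(x+v)-\bar h_N(x)\|_p\le C,\qquad\|h^\sharp(x+v)-h^\sharp(x)\|_p\le CN^{-1/(2p)} .
\]
\end{lem}
\begin{proof}
Let $z,z'$ be within $N^{-1/2}$ of $x$, and let $r$ be the distance between the sets $\{z,z+v\}$ and $\{z',z'+v\}$. Join each pair by two segments at angles $\pm\pi/4$ to $v$, bending the two paths away from each other. Points at arclengths $\tau,\tau'$ from the nearest ends of the two paths are then at distance at least $c(r+\tau+\tau')$.

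By Lemma~\ref{lem:facet}, the covariance of the two height increments is at most $C\exp(-cNr)$, up to a negligible error. The case $z=z'$ and Lemma~\ref{lem:indep} give the first bound. Averaging over $z,z'$ shows that $Y=h^\sharp(x+v)-h^\sharp(x)$ has variance $O(1/N)$. Finally, $\EE|Y|^p\le\|Y\|_2\|Y\|_{2p-2}^{p-1}$, and the last factor is bounded.
\end{proof}

Chaining this estimate, we obtain
\begin{equation}\label{eq:flat}
\|h^\sharp(x)-h^\sharp(y)\|_p\le\delta^{-C}N^{-1/(2p)}
\end{equation}
whenever $x$ and $y$ are joined by a path of $\delta^C$-deep points of length at most $\delta^{-C}$.

\begin{prop}\label{prop:moments}
For every $p$, the bound $\|\bar h_N(x)\|_p\le C\log^2N$ holds uniformly on compact subsets of $\cD^\circ$. For the Aztec diamond it holds everywhere.
\end{prop}
\begin{proof}
For the Aztec diamond, use Theorem~\ref{thm:var} and Lemma~\ref{lem:indep}.

In general, Lemma~\ref{lem:bulk} and the bent paths above give $\Var(h_N(x)-h_N(y))\le C\log N$, first locally and then on compact subsets of $\cL$. For two fixed distinct points of $\cL$, the covariance is bounded by Theorem~\ref{thm:cum}. So $\Var h_N(x)\le C\log N$, and Lemma~\ref{lem:indep} applies.

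Now let $x$ lie in a compact subset of a facet, and let $m$ be even. Choose $m$ distinct entry points $p$ of its component. By \eqref{eq:flat}, $h^\sharp(x)$ is within $O(1)$ in $L^m$ of each variable $h^\sharp(\x(p)+\eta v_p)$. The product of these $m$ variables has bounded mean, by Theorem~\ref{thm:cum} applied with fixed paths. H\"older's inequality gives $\|h^\sharp(x)\|_m^m\le C+C\|h^\sharp(x)\|_m^{m-1}$. So $\|h^\sharp(x)\|_m$ is bounded, and by Lemma~\ref{lem:flat} so is $\|\bar h_N(x)\|_m$.
\end{proof}

\subsection{Rewriting the cumulants}

This step follows \cite[Section 4]{BN25}. Extend $q$ to each facet $\cF_\cO$ by choosing any value in $\cO$. The cumulant kernels of $\mathfrak h_e$ are
\[
\kappa_m(x_1,\dots,x_m)=\frac{\one_{m=2}}\pi\,\mathcal G(q(x_1),q(x_2))+\kappa\bigl[X_e\cdot\vec f(q(x_1)),\dots,X_e\cdot\vec f(q(x_m))\bigr],
\]
where $\mathcal G=0$ if either argument is real.

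\begin{lem}\label{lem:identify}
If $\gamma_j$ ends at $q(x_j)$ for each $j$, then the main term of \eqref{eq:cum} equals $\kappa_m(x_1,\dots,x_m)$.
\end{lem}
\begin{proof}
Let $\mathcal B=d_{u_1}d_{u_2}\log E(u_1,u_2)$. On any compact Riemann surface,
\begin{equation}\label{eq:cyc}
(-1)^{m-1}\sum_\pi\prod_jS(u_{\pi(j)},u_j)=\one_{m=2}\,\mathcal B+\Bigl(\prod_{j=1}^m\vec\omega(u_j)\cdot\nabla\Bigr)\log\theta(e).
\end{equation}
This is proved in \cite[Section 4.4]{BN25}. It also follows from Fay's determinant formula \cite{Fay73},
\[
\det\bigl[E(u_i,v_i)S(u_i,v_j)\bigr]_{i,j}=\frac{\theta\bigl(e+\sum_i(v_i-u_i)\bigr)}{\theta(e)}\exp\sum_{i<j}\int_{u_i}^{v_i}\int_{u_j}^{v_j}\mathcal B .
\]
One differentiates once in each $v_i$ at $v_i=u_i$, and passes from moments to cumulants on both sides.

We have $\int_{[\gamma_j]}\vec\omega=\frac1{2\pi}\T\vec f(q_j)$, where $q_j=q(x_j)$. As a function of $q_1$, the integral $\int_{[\gamma_1]}\int_{[\gamma_2]}\mathcal B$ is harmonic, apart from the singularity $-\frac1{2\pi^2}\log|q_1-q_2|$ when $q_2\in\cR_0$. It vanishes on $A_0$. On $A_i$ it equals $\int_{[\gamma_2]}\omega_i$, because the $B_i$-period of $\mathcal B$ is $2\pi\ii\,\omega_i$. Hence
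\[
\int_{[\gamma_1]}\int_{[\gamma_2]}\mathcal B=\frac1\pi\mathcal G(q_1,q_2)+\frac1{2\pi}\vec f(q_1)\cdot\T\vec f(q_2).
\]
Integrate \eqref{eq:cyc} and compare with \eqref{eq:mgf}.
\end{proof}

\subsection{Convergence of the field}

\begin{proof}[Proof of Theorems~\ref{thm:aztec} and~\ref{thm:az}]
For the Aztec diamond, let $\mathcal K$ be a compact neighborhood of $\overline\cD$. In general, let $\mathcal K\subset\cD^\circ$ be a compact neighborhood of the support of $\chi$.

\emph{Cumulants at most points.} Remove from $\mathcal K^m$ the tuples in which some point is within $C\delta^{\beta_m}$ of another point, of the arctic curve, or of $\partial\cD$. The removed set has measure $O(\delta^{\beta_m})$. Consider a remaining tuple. If one of its points is outside $\cD$, both sides of \eqref{eq:kernel} below vanish.

Otherwise, move each facet point to $\x(p)+\eta v_p$, using distinct entry points $p$. By Lemma~\ref{lem:geom}, \eqref{eq:flat}, Proposition~\ref{prop:moments} and H\"older's inequality, this changes the cumulant of the $h^\sharp(x_j)$ by $O(N^{-c})$. Since $\x$ is Lipschitz, the images of the liquid points are far enough apart for separated paths to exist. Average Theorem~\ref{thm:cum} over the $m$ discs. The kernel $\kappa_m$ varies by at most $\delta^{-C}N^{-1/2}$ on these discs, so Lemma~\ref{lem:identify} gives
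\begin{equation}\label{eq:kernel}
\kappa[h^\sharp(x_1),\dots,h^\sharp(x_m)]=\kappa_m(x_1,\dots,x_m)+O(N^{-c}).
\end{equation}

\emph{The removed set.} The left side of \eqref{eq:kernel} is always $O(\log^{2m}N)$, by Proposition~\ref{prop:moments}. The kernel $\kappa_m$ is bounded for $m\ge3$. Since $\x$ is Lipschitz, $|\kappa_2(x,y)|\le C+C\bigl|\log|x-y|\bigr|$. Therefore \eqref{eq:kernel} holds in $L^p(\mathcal K^m)$ for every $p<\infty$, with a smaller $c$. The same argument applies when some of the variables are fixed at points $y_i$.

\emph{Removing the averaging.} We may assume $s<1$. The Fourier multiplier of the averaging differs from $1$ by at most $C(N^{-1/2}|\xi|)^s$. By Proposition~\ref{prop:moments}, every $L^p$ norm of $\|\chi(\bar h_N-h^\sharp)\|_{H^{-s}}$ is therefore $O(N^{-s/2}\log^2N)$. Here $\chi=1$ for the Aztec diamond. Together with \eqref{eq:kernel} and Proposition~\ref{prop:mean}, this proves the statement about cumulants.

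\emph{Tightness.} The kernel of $(1-\Delta)^{-s}$ is $O(|x-y|^{2s-2})$, which is locally in $L^{p'}$ for some $p'>1$. By \eqref{eq:kernel} with $m=2$ and H\"older's inequality, $\EE\|\chi h^\sharp\|_{H^{-s}}^2$ is bounded. This holds for every $s>0$, and all supports lie in a fixed compact set. By Rellich's theorem, $\chi h^\sharp$ is tight in each $H^{-s}$, and hence so is $\chi\bar h_N$.

\emph{Identification.} Any subsequence has a further subsequence along which $e_N-k_N\to e$, for some $k_N\in\ZZ^g$. The linear functionals of $(\mathfrak h_e,X_e)$ are sub-Gaussian, so they are determined by their moments. Thus $(\chi\bar h_N,Z-k_N)$ and $(\chi\mathfrak h_{e_N},X_{e_N}-k_N)$ both converge in law to $(\chi\mathfrak h_e,X_e)$. The L\'evy--Prokhorov distance is invariant under translations, so it tends to zero.
\end{proof}

\section{Steepest descent arguments}\label{sec:steep}

\subsection{Descending paths}

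As in \cite{BB23}, global contours come from the maximum principle.

\begin{lem}\label{lem:descent}
Let $\cE$ be a divisor on the angles, of degree $-1$ or $-2$, with a positive coefficient and with $\sum_a|\cE(a)|\le k$. From any $\zeta\in\overline{\cR_0}\setminus\{\text{angles}\}$ there is a path to a zero of $E_\cE$, made of at most $k^C$ segments, on which $|E_\cE|\le k^C|E_\cE(\zeta)|$. Consequently, if $\cE=\cE_\wh-\cE_\bl$ satisfies these hypotheses, then
\begin{equation}\label{eq:Abound}
|A^\zeta(\bl,\wh)|\le k^C|E_{\cE_\wh-\cE_\bl}(\zeta)| .
\end{equation}
\end{lem}
\begin{proof}
Let $a_0$ be a zero, and put $W=\log|E_{\cE-(\deg\cE)a_0}|$. This function is invariant under conjugation and harmonic off the angles. It tends to $-\infty$ exactly at the zeros of $E_\cE$. By the minimum principle, $\zeta$ is joined to one of them inside $\{W<W(\zeta)+1\}$. Fold this path into $\overline{\cR_0}$.

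We have $W\le\log|E_\cE|+C$ everywhere. Outside the discs of radius $c/k$ around the angles, $\log|E_\cE|\le W+C\log k$. Inside such a disc, $|E_\cE|$ is comparable to a constant times a power of the distance to the center. So we may go radially to the first zero whose disc we meet, and go around the other discs. If $\zeta$ lies in one of the other discs, we first leave it radially. Outside the discs $W$ is $Ck^2$-Lipschitz, so the path can be taken polygonal with $k^C$ segments.
\end{proof}

When these paths serve as contours in \eqref{eq:inverse}, we take $k=CN$ and end them on $A_0$ at distance $c/N$ from the zero. Perturbations of size $N^{-3}$ preserve their bounds. We may therefore assume that two contours have at most $N^C$ crossings and satisfy $\iint|du||dv|/d(u,v)\le N^C$.

\subsection{Steepest descent in the bulk and near the edge}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
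The angles, and the zeros of $\Omega_{\x(q)}$ other than $q$ and $\bar q$, are real and at distance at least $\delta$ from $q$. Away from the real locus, the claim follows from the quadratic Taylor expansion and \eqref{eq:size}.

Near the real locus, use a real coordinate with $\im q=\sigma$, and write $\Omega_{\x(q)}=(z-q)(z-\bar q)a(z)\,dz$. The function $a$ is real on the real axis. Near $q$ it satisfies $|a|\ge\delta^C$ and $|a|+|a'|\le\delta^{-C}$. Along a geodesic with unit direction $\vartheta$,
\[
V_q=\re\Bigl[a(q)\bigl(\ii\sigma\vartheta^2\tau^2+\tfrac13\vartheta^3\tau^3\bigr)\Bigr]+O\bigl(\delta^{-C}(\sigma+|\tau|)|\tau|^3\bigr).
\]
The descent direction is given by $\ii a(q)\vartheta^2<0$, which shows the Lipschitz claim.

If $\sigma\ge\rho$, the quadratic term dominates. If $\sigma<\rho$, then $a(q)$ is nearly real, and the segment makes an angle close to $\pi/4$ with the real axis. Take $\vartheta$ pointing upward. The main term is then $-|a(q)|\tau^2\bigl(\sigma+(1+o(1))\tau/(3\sqrt2)\bigr)$, and on the segment $\tau\ge-(\sqrt2+o(1))\sigma$. This gives the stated bound. Such segments were also used in \cite{BF14,BN25}.

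On the real axis $\Omega_{\x(q)}=|z-q|^2a(z)\,dz$. So $V_q$ decreases along the real continuation, by at least $\delta^C\rho^3$ in total. The argument for $c'_q$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:localize}]
Extend both ends of $c_q$ by the paths of Lemma~\ref{lem:descent} for $-\cE_\bl$, obtaining $C_\ed$. Extend $c'_q$ by the paths for $\cE_\wh$, obtaining $C'_\ed$. Near $q$,
\[
-\log|E_{\cE_\bl}|=N\phi(q)+NV_q+O(N\eta\log N).
\]
So $\exp(-N\phi(q))/|E_{\cE_\bl}|$ is at most $\exp(N\rho^7)$ on $c_q$, and at most $\exp(-\frac34N\rho^4)$ on the added parts. The same bounds hold for $\exp(N\phi(q))|E_{\cE_\wh}|$ on $C'_\ed$.

Since $\bl$ and $\wh$ are adjacent, $|E_{\cE_\wh-\cE_\bl}|\ge c$ everywhere. Hence $C_\ed$ and $C'_\ed$ cross only at $q$. Their endpoints therefore interlace on $A_0$, and so lie in four different runs. Thus the pair is admissible, up to reversing both paths.

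Now apply \eqref{eq:inverse}. In the double integral, the terms with a variable on an added part obey the stated error bound. In case (b) the only crossing is $q$. In case (a) every crossing lies on an added part, and $E_{\cE_{\wh'}-\cE_\bl}$ has a zero because the vertices are far apart. So \eqref{eq:Abound} bounds the terms $A^\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
Let the edges be at $x$ and $y$, with $r=|x-y|$. We may assume that $Nr$ is large. Repeat the previous construction at $q=q(x)$ and $q'=q(y)$, now with $\rho$ a small constant. In a small enough neighborhood, $c_q$ and $c'_{q'}$ cross once, transversally, at a point $\zeta$. After division by $\Gamma$, the added parts contribute $O(\exp(-cN))$.

Since $d(q,q')\ge cr$, the remaining double integral is at most
\[
C\Gamma\iint\frac{\exp(-cN(\tau^2+\tau'^2))}{d(u,v)}\,d\tau\,d\tau'\le C\Gamma\Bigl(\frac1{Nr}+\frac{\exp(-cNr^2)}{\sqrt N}\Bigr)\le\frac{C\Gamma}{Nr}.
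\]
At $\zeta$ we have $\exp(N(U_x-U_y))\le\Gamma$. The gradient of $U_x-U_y$ has size of order $r$ there, because $\Omega^{x-y}$ has only real zeros. Integrate $\psi_\bl\psi_{\wh'}$ along a descending segment of fixed length, and use \eqref{eq:Abound} with $k=CNr$ at its far end. This gives $|A^\zeta(\bl,\wh')|\le C\Gamma/(Nr)$. The factors $\Gamma$ cancel in $K^{-1}(\bl,\wh')K^{-1}(\bl',\wh)$.
\end{proof}

\subsection{Steepest descent in a facet}

\begin{proof}[Proof of Lemma~\ref{lem:facet}]
Say that $U_x$ is low at $r_2,r_4$ and high at $r_1,r_3$. For an edge $\ed=\wh\bl$ near $x$, let $C_\ed$ consist of the arc $r_2r_4$ through $r_3$, extended at both ends by the paths of Lemma~\ref{lem:descent} for $-\cE_\bl$. Let $C'_\ed$ consist of the arc $r_1r_3$ through $r_2$, extended by the paths for $\cE_\wh$.

For any two edges near $x$, on the added parts we have
\[
|E_{\cE_{\wh'}}(v)/E_{\cE_\bl}(u)|\le\exp(-N\delta),\qquad\log|E_{\cE_{\wh'}-\cE_\bl}|=O(N\delta^2).
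\]
So the added parts of $C_\ed$ and $C'_{\ed'}$ are disjoint, at distance at least $\exp(-C/\delta)$. Push both arcs slightly into $\cR_0$, the first further than the second. The contours then cross exactly once, near $r_3$. As before, this shows that they are admissible up to orientation.

Return the two arcs to $\cO$, the second one first. They cancel with their conjugates, and the crossing lands on $\cO$. Hence
\[
K^{-1}(\bl,\wh')=\pm A^\cO(\bl,\wh')+O(\exp(-N\delta/2)),
\]
with the sign $+$ when $\ed=\ed'$. This gives the edge probabilities.

Let the edges be at $y$ and $y'$, with $Nr$ large. The function $U_y-U_{y'}$ oscillates by at least $cr$ on a fixed compact arc of $\cO$, because $\Omega^v$ has finitely many zeros for each unit vector $v$. Apply \eqref{eq:Abound} to $A^\cO(\bl,\wh')$ at its minimum, and to $A^\cO(\bl',\wh)$ at its maximum. The product is at most $C\exp(-cNr)$. Each factor is at most $\exp(CN\delta^3)$, so the cross terms are negligible.

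Near the corner $x_0$, the families $j_0$ and $j_0+1$ are runs by themselves. Say that $j_0$ is the positive one, the other case being symmetric. Move the crossing in \eqref{eq:inverse} to $o$. Then $K^{-1}-A^o$ is a double integral with $u$ on small circles around the angles of family $j_0$, and $v$ on small circles around those of family $j_0+1$.

The function $U_{x_0}$ is regular at these angles, and $\Omega_{x_0}$ has no extra zeros. So $U_{x_0}$ increases strictly along $A_0$, from $-\infty$ at family $j_0-1$ to $+\infty$ at family $j_0+2$. The double integral is therefore $O(\exp(-cN))$ near $x_0$. For $x\in\cD$ near $x_0$, the function $U_x$ runs from $+\infty$ to $-\infty$ on $o$ and increases somewhere in between. Hence $x\in\cF_o$.
\end{proof}

\subsection{A variance bound on the whole Aztec diamond}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
The second statement follows from the first, by Lemma~\ref{lem:indep}, Bernstein's inequality and a union bound. Neighboring heights differ by at most one, and boundary heights are deterministic. So we may take $\f=(k,l)$ with $k,l$ even and $0<k,l<2N$.

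\paragraph{An exact formula.} The dual path $(k,0),(k+1,1),(k,2),\dots,(k,2N)$ passes through $\f$. Up to sign, $\Var h_N(\f)$ is the sum of $\Cov(\one_{\wh\bl},\one_{\wh'\bl'})$ over crossed edges $\wh\bl$ below $\f$ and $\wh'\bl'$ above $\f$.

For $K^{-1}(\bl,\wh')$, move the crossing in \eqref{eq:inverse} to the gap between $I_2$ and $I_3$. For $K^{-1}(\bl',\wh)$, move it to the gap between $I_4$ and $I_1$. By \eqref{eq:aztec}, the poles of $\psi_\bl\psi_{\wh'}$ lie in $I_1\cup I_2$. Unless the vertices are adjacent, this form has a zero in $I_3$. Likewise, $\psi_{\bl'}\psi_\wh$ has its poles in $I_2\cup I_3$ and, unless the vertices are adjacent, a zero in $I_1$. In all cases both terms $A^\zeta$ vanish.

The two sums over edges telescope by \eqref{eq:fay}. The boundary kernel $S_{(k,0)}(u,v)$ has no pole at $v\in I_1$, and $S_{(k,2N)}(u,v)$ has none at $v\in I_3$. So the boundary terms drop out, and
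\begin{equation}\label{eq:var}
\Var h_N(\f)=\frac{\pm1}{(2\pi\ii)^4}\oint\!\oint\!\oint\!\oint S_\f(u_2,u_1)S(u_1,u_4)S_\f(u_4,u_3)S(u_3,u_2).
\end{equation}
Here $u_j$ runs over small circles around $P_j=I_j\cap\operatorname{supp}\cE_\f$.

\paragraph{Deforming the contours.} The function $W=-\log|E_{\cE_\f}|$ equals $+\infty$ on $P_2\cup P_4$ and $-\infty$ on $P_1\cup P_3$. Let $\lambda$ be the supremum of the levels above which some path in $\cR$ joins $P_2$ to $P_4$. No component of $\{W>\lambda\}$ meets both $P_2$ and $P_4$. Also, no component of $\{W<\lambda\}$ meets both $P_1$ and $P_3$. Otherwise, by folding into the planar domain $\overline{\cR_0}$, we would obtain two disjoint paths with interlacing ends on $A_0$.

For $j=2,4$, let $R_j$ be the union of the components of $\{W>\lambda+1\}$ that meet $P_j$. For $j=1,3$, use $\{W<\lambda-1\}$ instead. These four sets have disjoint closures. By Cauchy's theorem we may therefore integrate $u_j$ over $\partial R_j$. On these curves $|W-\lambda|=1$, so
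\begin{equation}\label{eq:var2}
\Var h_N(\f)\le C\int_{\partial R_1\times\dots\times\partial R_4}\ \prod_{j\in\ZZ/4\ZZ}\frac{|du_j|}{d(u_j,u_{j+1})} .
\end{equation}

\paragraph{Geometry of the level sets.} Let $\mathcal Z$ consist of the angles and the zeros of $\partial W$. It has boundedly many points. Put $r(u)=d(u,\mathcal Z)$, and let $D$ be the diameter of $\{u_1,\dots,u_4\}$. We claim the following.
\begin{enumerate}[(i)]
\item A level set of $W$ has length at most $Ct$ in any disc of radius $t$.
\item $D\ge c\,r(u_2)$.
\item For $u\in\partial R_j$ we have $\int_{\partial R_{j\pm1}}|dv|/d(u,v)\le C\log N$.
\item $D\ge cN^{-2}$.
\end{enumerate}

By \eqref{eq:size} and Cauchy's estimate, $\partial W$ is nearly constant, in relative terms, on the disc of radius $cr(u)$ around $u$. There each level set lies on a single nearly straight arc of that level. This gives (ii), because $u_2$ and $u_4$ lie in different components of $\{W>\lambda\}$. It also gives (i), because boundedly many such discs are needed for each dyadic value of $r$.

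Let $\nu(u)$ be the distance from $u$ to $\operatorname{supp}\cE_\f$. Then $|\nabla W|\le CN/\nu$. So points $u,v$ on the two different levels satisfy $d(u,v)\ge c\nu(u)/N$. On the disc of radius $c/N$ around a point $a\in\operatorname{supp}\cE_\f$, the function $W$ is radially monotone and equals $-\cE_\f(a)\log\nu+\text{const}+O(1)$.

If $\nu(u)\ge c/(2N)$, then $d(u,v)\ge cN^{-2}$. Otherwise either $\nu(v)\asymp\nu(u)$ or $d(u,v)\ge c/(2N)$. In every case $d(u,v)$ takes only $O(\log N)$ dyadic values, and (iii) follows from (i).

If (iv) failed for a small enough constant, all four points would lie in one disc of radius $c/N$ around such a point $a$. Radial segments would then join $u_2$ to $u_4$ in $\{W>\lambda\}$, or $u_1$ to $u_3$ in $\{W<\lambda\}$. This is impossible.

\paragraph{Bounding the integral.} Consider the part of \eqref{eq:var2} where $t\le D\le2t$. By (ii), all four points lie in one of boundedly many discs of radius $Ct$. By the triangle inequality, at least two of the four distances $d(u_j,u_{j+1})$ are at least $t/6$. Bound these two factors by $Ct^{-2}$.

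Integrate out the other two factors by (iii), and the last two variables by (i). This part of the integral is at most $Ct^{-2}\cdot\log^2N\cdot t^2$. By (iv) there are $O(\log N)$ dyadic values of $t$, which proves the theorem.
\end{proof}

\appendix

\section{Removing the assumption on the spectral curve}\label{app:A}

Generic periodic weights on a minimal graph are gauge equivalent to Fock's weights on their spectral curve, the angles being its points at infinity; see \cite{Foc15} and \cite[Theorem 49 and Remark 50]{BCT22}. That all periodic weights are of Fock's form is stated in \cite{BBG26}. We recall the limiting argument; see \cite{Ich26} for a study of such degenerations.

Approximate the given weights by generic ones. The limiting spectral curve is a Harnack curve. Its only singularities are isolated real nodes, which are limits of compact ovals \cite{KOS06,KO06}. Its normalization $\cR$ is an M-curve. The angles converge. Different families remain in disjoint arcs, because they lie on different toric boundary divisors.

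By \cite[Chapter III]{Fay73}, the diagonal entries of $\T$ that belong to the pinched ovals tend to infinity, and all other entries stay bounded. The remaining block of $\T$, the remaining holomorphic forms, and the prime form away from the nodes converge to those of $\cR$. In the theta series, every term with a nonzero pinched index therefore tends to zero. So the theta function converges to that of $\cR$, uniformly on real arguments.

Pass to a subsequence along which the parameter $e$ converges modulo the integer lattice. The face weights of \eqref{eq:K} then converge to Fock's face weights on $\cR$. They also converge to the given face weights, which determine the dimer measure on $\G_N$.

\section{Verification of the inverse Kasteleyn formula}\label{app:B}

\paragraph{The shape of $\G_N$.} Along the line $\ell_j=0$, the functions $\ell_{j-1}$ and $\ell_{j+1}$ vary in opposite directions. So a vanishing entry $\ell_j(x)$ lies between entries of opposite signs, unless $x$ is on side $j$. Such an entry does not affect the number of sign changes.

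Hence, for large $N$, no edge has more than four sign changes. Near side $j$, membership in $\G_N$ is a condition on the sign of $L_j$. Near a convex corner both such conditions are required, and near a concave corner one of them suffices.

By the cyclic order around vertices of degree at least three, all crossings between tracks of consecutive families have the same sign. So two such tracks cross exactly once. Thus $\G_N$ consists of the edges crossed or enclosed by a simple closed curve made of $n$ tracks, and $K$ restricts to a Kasteleyn matrix of $\G_N$.

Near any point of $\overline\cD$, the run that contains a family $j$ is determined by the sign of $L_j$. Since $\overline\cD$ is simply connected, the runs can be numbered consistently. Runs $2$ and $4$ of an edge then depend only on its black vertex, and runs $1$ and $3$ only on its white vertex.

\paragraph{A vanishing property.} Let $p\in I_j$, and suppose that $\wh'$ has a neighbor $\bl'$ with $L_j(\bl')>L_j(\bl)$. We claim that
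\begin{equation}\label{eq:vanish}
A^p(\bl,\wh')=0 .
\end{equation}
If $L_j(\wh')>L_j(\bl)$, then $E_{\cE_{\wh'}-\cE_\bl}$ has a zero and no pole in $I_j$, and the claim is clear.

Otherwise a track of family $j$ crosses $\wh'\bl'$ and separates $\bl$ from $\bl'$. Apply $A^pK=I$ at the black vertices along this track. Their neighbors off the track contribute zero, by the first case. So the values of $A^p(\bl,\cdot)$ at consecutive white vertices of the track are nonzero multiples of each other. Far along the track these values vanish, since $I_j$ contains no pole and one of $I_{j\pm1}$ contains zeros. This proves \eqref{eq:vanish}.

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Fix $\ed'$ and $C'$, and let $Q(\bl)$ be the right side of \eqref{eq:inverse}. By Lemma~\ref{lem:cross}, it depends only on the endpoints of $C$.

An endpoint of $C$ may slide through any arcs $I_j$ with $L_j(\bl)\le0$ without changing $Q(\bl)$. Indeed, $\psi_\bl$ has no poles there. If the endpoint passes an endpoint $p\in I_j$ of $C'$, then $L_j(\bl')>0$, and the new term vanishes by \eqref{eq:vanish}. In particular, $Q(\bl)$ does not depend on the edge of $\G_N$ chosen at $\bl$.

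Let $\wh$ be a white vertex of $\G_N$. Use one path $C$, from its run $1$ to its run $3$, for all its neighbors $\bl$ in $\G$. Summing \eqref{eq:fay} around $\wh$ gives $\sum_\bl K(\wh,\bl)\psi_\bl=0$. Since $KA^\zeta=I$,
\[
\sum_{\bl\sim\wh}K(\wh,\bl)Q(\bl)=(C\cdot C')\one_{\wh=\wh'}=\one_{\wh=\wh'} .
\]
If $\wh\bl$ is not an edge of $\G_N$, one of the two arcs between the ends of $C$ contains no family with $L_j(\bl)>0$. Then $C$ can be shrunk to a point, and $Q(\bl)=0$.

So \eqref{eq:inverse} is a right inverse of $K$ on $\G_N$. Exchanging the roles of the two colors gives a left inverse. Hence $K$ is invertible, and \eqref{eq:inverse} is its inverse.
\end{proof}

\end{document}
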